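\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\bR{\mathbb{R}}
\newcommand\bZ{\mathbb{Z}}
\newcommand\bM{\mathbb{M}}
\newcommand\cA{\mathcal{A}}
\newcommand\cC{\mathcal{C}}
\newcommand\cF{\mathcal{F}}
\newcommand\cK{\mathcal{K}}
\newcommand\cR{\mathcal{R}}
\newcommand\cS{\mathcal{S}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Nonlocal equations with VMO coefficients]{Sobolev regularity for nonlocal equations with VMO coefficients and the Kakeya maximal conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

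\begin{abstract}
We study $Lu-\lambda u=f$ in $\mathbb{R}^d$, where $L$ is a symmetric stable operator of order $\sigma\in(0,2)$ in nondivergence form. Its spectral measure may be singular, and is only required to have vanishing mean oscillation in $x$ with respect to a weak metric.
We prove that maximal $L_p$-regularity and unique solvability hold above a critical exponent and fail below it. The critical exponent is the one at which the norm of the Nikodym maximal operator for $\delta$-tubes grows like $\delta^{-\sigma}$.
If $\sigma\geq(d-2)/(d+2)$, in particular if $d\leq2$ or $\sigma\geq1$, the $L_p$ theory holds exactly when $p>d/(1+\sigma)$, and it fails otherwise even for smooth coefficients.
The validity of this range for all $\sigma$ is equivalent to the Kakeya maximal conjecture in $\mathbb{R}^d$.
The positive results come from a VMO theorem for finite-dimensional families of L\'evy measures. It also covers the generator of $dX=A(X)\,dZ$ with $A\in\mathrm{VMO}$: for $p>\max\{1,d/\sigma\}$ when $Z$ is a general nondegenerate L\'evy process of order $\sigma$, and for all $p>1$ when $Z$ has a bounded measurable kernel.
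\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the equation
\begin{equation}\label{eq}
Lu-\lambda u=f\quad\text{in }\bR^d,
\end{equation}
where $\lambda>0$ and $L$ is a nonlocal operator of order $\sigma\in(0,2)$ in nondivergence form. The principal examples are the symmetric stable operators
\begin{equation}\label{stable}
Lu(x)=-\int_{|a|\leq1}\partial_a^\sigma u(x)\,m_x(da).
\end{equation}
Here $m_x$ is a finite measure on the closed unit ball of $\bR^d$, and
\begin{equation}\label{dir}
\partial_a^\sigma u(x):=c_\sigma\int_0^\infty\big(2u(x)-u(x+ta)-u(x-ta)\big)\frac{dt}{t^{1+\sigma}}
\end{equation}
is the fractional Laplacian along $a$, normalized to have symbol $|a\cdot\xi|^\sigma$. The measure $m_x$ plays the role of the coefficient matrix and may be singular.

In probabilistic terms, let $Z^1,\dots,Z^k$ be independent one-dimensional symmetric stable processes. The equation $dX_t=\sum_ib_i(X_{t-})\,dZ_t^i$ has generator $-\sum_i\partial^\sigma_{b_i(x)}$, which is \eqref{stable} with $m_x=\sum_i\delta_{b_i(x)}$. The process jumps along lines that turn with $x$. Its jump measures at two nearby points are therefore typically mutually singular, however smooth the $b_i$ are.

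We ask for which $p$ the estimate
\begin{equation}\label{est}
\|(-\Delta)^{\sigma/2}u\|_{L_p}+\lambda\|u\|_{L_p}\leq N\|Lu-\lambda u\|_{L_p}
\end{equation}
and unique solvability in $H_p^\sigma$ hold for large $\lambda$, when $L$ is elliptic and $x\mapsto m_x$ has vanishing mean oscillation (VMO). We show that they hold for $p>p_*$ and fail for $p<p_*$, where $p_*=p_*(d,\sigma)$ is defined in \eqref{pstar} through the Nikodym maximal function. By the theorems of C\'ordoba \cite{C77} and Wolff \cite{W95},
\[
p_*=\max\Big\{1,\frac d{1+\sigma}\Big\}\qquad\text{whenever}\qquad\sigma\geq\frac{d-2}{d+2}.
\]
For $p\leq d/(1+\sigma)$ the estimate fails even with smooth coefficients. For instance, there is an $L_2$ theory if and only if $\sigma>(d-2)/2$, and so never when $d\geq6$. The validity of \eqref{est} with $p=d$ for every order $\sigma$ turns out to be equivalent to the Kakeya maximal conjecture in $\bR^d$.

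For second-order equations, VMO coefficients give $W_p^2$ solvability for every $p\in(1,\infty)$. This is the theorem of Chiarenza, Frasca, and Longo \cite{CFL93}; see Krylov \cite{K07} for the whole space. Finding its nonlocal counterpart has been a recurring question.

When the jump measure does not depend on $x$, the $L_p$ theory is available for all $p$. See \cite{DK12} for measurable kernels and \cite{Z13,DR25} for singular measures. For bounded kernels $K(x,y)|y|^{-d-\sigma}$, H\"older continuity in $x$ was treated in \cite{MP14,DJK23}. Ryu \cite{R26} weakened this to Dini continuity, and Dong, Jung, and Kim \cite{DJK26} to square-Dini continuity. The last condition is sharp: adapting an example of Liu \cite{L26}, the papers \cite{R26,DJK26} show that uniform continuity does not suffice. Thus no VMO theorem holds for the class of all bounded kernels. All of these continuity conditions imply continuity in total variation, so they exclude $\sum_i\partial^\sigma_{b_i(x)}$ as soon as the directions vary.

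The closest earlier result for such operators is due to Bass and Chen \cite{BC06}. For continuous $b$ and sufficiently large $p$, they proved that the operator with symbol $|b(x)\cdot\xi|^\sigma/\sum_j|\xi_j|^\sigma$ is bounded on $L_p$, and they deduced weak uniqueness for the stochastic equation. Fern\'andez-Real and Ros-Oton \cite{FR24} obtained Schauder and Cordes--Nirenberg estimates for singular kernels, measuring the dependence on $x$ in a Kantorovich-type norm, as we do. That focusing of the jump directions can produce unbounded transition densities was observed in \cite{KRS21,KKS21}. Our smooth counterexample uses the same geometry.

The contribution of this paper has two parts. The first is a nonlocal Chiarenza--Frasca--Longo theorem for all mixtures of a finite-dimensional family of L\'evy measures, under a single-scale maximal inequality. It includes stable operators, generators of L\'evy-driven stochastic equations, and rough bounded kernels that depend on $x$ through finitely many VMO parameters. The second is the proof that, for stable operators, this maximal inequality is also necessary, up to the endpoint.

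The link with tubes arises as follows. Suppose that $u$ oscillates at frequency $1/\delta$, so that $u$ has size $\delta^\sigma v$, where $v=(-\Delta)^{\sigma/2}u$. Jumps of length one in the direction $b(x)$ then contribute $\delta^\sigma$ times an average of $v$ over a $1\times\delta$ tube centered at $x$. The coefficient is free to choose the worst tube at every point. The theory should therefore hold precisely when the Nikodym maximal operator has norm smaller than $\delta^{-\sigma}$.

To prove this, we first pass from one scale to all scales by the bootstrapping argument of \cite{NSW78,CDR86}. Next, a Neumann series in the long jumps yields one maximal operator that dominates the kernels of all frozen operators and of their inverses. We control the supremum over the parameter by chaining and an exponential good-$\lambda$ inequality, an idea taken from Grafakos, Honz\'ik, and Seeger \cite{GHS06}. Krylov's mean oscillation method \cite{K07} then gives \eqref{est}. For the converse, we use random translations, as in Stein \cite{S61} and Sawyer \cite{S66}, to turn a bad configuration of tubes into a vector field for which every $\lambda\geq0$ is an approximate eigenvalue.

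Section \ref{sec_main} states the results. Section \ref{sec_aux} contains two maximal inequalities, and Section \ref{sec_analysis} the kernel estimates. The positive results are proved in Section \ref{sec_proof}. The counterexamples and the equivalence with the Kakeya conjecture are in Section \ref{sec_counter}.

\section{Main results}\label{sec_main}

\subsection{Notation and function spaces}

We write $\|\cdot\|_p$ for the norm of $L_p=L_p(\bR^d)$, and $(g)_E=\fint_Eg$ for the average of $g$ over $E$. For a ball or cube $B$, the concentric dilate is $KB$. The Hardy--Littlewood maximal operator is $\bM$, and $\bM_qg:=(\bM|g|^q)^{1/q}$. The dyadic sharp function is $g^\#(x):=\sup_{Q\ni x}\fint_Q|g-(g)_Q|$, where $Q$ runs over dyadic cubes. We use $\hat g(\xi)=\cF g(\xi)=\int e^{-ix\cdot\xi}g(x)\,dx$ and $\partial^\sigma:=(-\Delta)^{\sigma/2}$. The Bessel potential space $H_p^\sigma$ is normed by $\|u\|_p+\|\partial^\sigma u\|_p$, and $C_c^\infty$ is dense in it.

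Let $y^{(\sigma)}$ be $0$ if $\sigma<1$, $y1_{|y|<1}$ if $\sigma=1$, and $y$ if $\sigma>1$. For a measure $\mu$ on $\bR^d\setminus\{0\}$, set
\begin{align*}
L_\mu u(x)&:=\int\big(u(x+y)-u(x)-y^{(\sigma)}\cdot\nabla u(x)\big)\,\mu(dy),\\
\psi_\mu(\xi)&:=\int\big(1-e^{i\xi\cdot y}+i\xi\cdot y^{(\sigma)}\big)\,\mu(dy).
\end{align*}
Thus $L_\mu$ has symbol $-\psi_\mu$. Finite measures on a compact set are compared in the bounded Lipschitz norm, which metrizes weak convergence:
\[
\|m-m'\|_*:=\sup\Big\{\int\phi\,d(m-m'):\ |\phi|\leq1,\ \operatorname{Lip}\phi\leq1\Big\}.
\]

\subsection{Nonlocal equations with VMO coefficients}

Our operators are mixtures of a family $\{\nu_a\}$ of L\'evy measures. We abbreviate $L_a:=L_{\nu_a}$ and $\psi_a:=\psi_{\nu_a}$, and put
\begin{equation}\label{op}
Lu(x):=\int_\cA L_au(x)\,m_x(da)=L_{\mu_x}u(x),\qquad\mu_x:=\int_\cA\nu_a\,m_x(da).
\end{equation}

\begin{assumption}\label{as_fam}
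Let $\Lambda\geq1$ and $\eta\in(0,1]$. The set $\cA\subset\bR^n$ is compact, with diameter at most $\Lambda$. For $a,b\in\cA$, $r>0$, and $\xi\in\bR^d$,
\begin{equation}\label{fam}
\nu_a(\{|y|\geq r\})\leq\Lambda r^{-\sigma},\qquad|\psi_a(\xi)-\psi_b(\xi)|\leq\Lambda|a-b|^\eta|\xi|^\sigma.
\end{equation}
If $\sigma=1$, then $\int_{r\leq|y|<r'}y\,\nu_a(dy)=0$ for $0<r<r'$. The measures $m_x$ are nonnegative, have mass at most $\Lambda$, and are weakly measurable in $x$.
\end{assumption}

By \eqref{fam}, the map $a\mapsto L_au(x)$ is continuous for $u\in C_c^\infty$. In particular, $a\mapsto\nu_a$ is vaguely continuous and \eqref{op} makes sense.

The range of $p$ is governed by the single-scale maximal operators
\[
\cK_{\delta,r}g(x):=\sup_{a\in\cA}\ r^\sigma\int_{r\leq|y|<2r}\Big(\fint_{B_{\delta r}(x+y)}|g|\Big)\,\nu_a(dy).
\]

\begin{assumption}[$p$]\label{as_max}
For some $\beta\in[0,\sigma)$, we have $\|\cK_{\delta,r}g\|_p\leq\Lambda\delta^{-\beta}\|g\|_p$ for all $\delta\in(0,1]$, $r>0$, and $g\in L_p$.
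\end{assumption}

Ellipticity is imposed on the mixtures only.

\begin{assumption}\label{as_ell}
For some $\kappa\in(0,1]$, we have $\re\psi_{\mu_x}(\xi)\geq\kappa|\xi|^\sigma$ for all $x,\xi\in\bR^d$.
\end{assumption}

\begin{assumption}[$\gamma$]\label{as_vmo}
For some $R_0>0$ and every ball $B$ of radius at most $R_0$,
\[
\fint_B\fint_B\|m_x-m_z\|_*\,dx\,dz\leq\gamma.
\]
\end{assumption}

We say that the coefficients are VMO if Assumption \ref{as_vmo} ($\gamma$) holds for every $\gamma>0$. The first theorem needs no regularity in $x$ and no ellipticity.

\begin{theorem}\label{thm_bound}
Let $p\in(1,\infty)$, and let Assumptions \ref{as_fam} and \ref{as_max} $(p)$ hold. There are $\alpha\in(0,1)$ and $N$, depending only on $d,n,\sigma,p,\eta,\beta,\Lambda$, such that for $u\in C_c^\infty$ the function
\begin{equation}\label{U}
U(x):=\sup_{a}|L_au(x)|+\sup_{a\neq b}\frac{|L_au(x)-L_bu(x)|}{|a-b|^\alpha}
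\end{equation}
satisfies $\|U\|_p\leq N\|\partial^\sigma u\|_p$. Consequently, $L$ extends to a bounded operator from $H_p^\sigma$ to $L_p$.
\end{theorem}

\begin{theorem}\label{thm_solv}
Let $p\in(1,\infty)$, and let Assumptions \ref{as_fam}, \ref{as_max} $(p)$, and \ref{as_ell} hold. There are $\gamma>0$ and $N$, depending only on $d,n,\sigma,p,\eta,\beta,\Lambda,\kappa$, with the following property. If Assumption \ref{as_vmo} $(\gamma)$ holds and $\lambda\geq NR_0^{-\sigma}$, then \eqref{est} holds for all $u\in H_p^\sigma$, and \eqref{eq} has exactly one solution $u\in H_p^\sigma$ for each $f\in L_p$.
\end{theorem}

For VMO coefficients, we summarize the boundedness of $L$, the estimate \eqref{est}, and unique solvability for large $\lambda$ by saying that \emph{the $L_p$ theory holds}.

\begin{corollary}\label{cor_sde}
$(i)$ Let $\nu$ satisfy $\nu(\{|y|\geq r\})\leq\Lambda r^{-\sigma}$ for all $r>0$ and $\re\psi_\nu(\xi)\geq\kappa|\xi|^\sigma$, and let $\nu$ be symmetric if $\sigma=1$. Let $A(x)$ be a VMO matrix with $A$ and $A^{-1}$ bounded, and let $\mu_x$ be the image of $\nu$ under $y\mapsto A(x)y$. Then the $L_p$ theory holds for $p>\max\{1,d/\sigma\}$. If $\nu(dy)\leq\Lambda|y|^{-d-\sigma}dy$, it holds for every $p\in(1,\infty)$.

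$(ii)$ Let $\mu_x(dy)=k(a(x),y)|y|^{-d-\sigma}dy$ satisfy Assumption \ref{as_ell}, where $a$ is a VMO map into a compact set $\cA\subset\bR^n$. Let $k\geq0$ be bounded, measurable in $y$, and H\"older continuous in $a$ uniformly in $y$, with the cancellation of Assumption \ref{as_fam} if $\sigma=1$. Then the $L_p$ theory holds for every $p\in(1,\infty)$.
\end{corollary}

\begin{remark}
The number $d/\sigma$ in $(i)$ cannot be lowered. Suppose that $\nu$ has an atom at $y_0$ and that $A(x)y_0=-x$ on an open set away from the origin. On that set $Lu\geq\nu(\{y_0\})u(0)$ for all $u\geq0$ supported near the origin. By scaling, $L$ is unbounded from $H_p^\sigma$ to $L_p$ for $p<d/\sigma$.

Corollary \ref{cor_sde} is consistent with the counterexamples of \cite{L26,R26,DJK26}, whose kernels carry an independent parameter at every dyadic jump size. Conversely, it does not contain the Dini and square-Dini theorems of \cite{R26,DJK26}.
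\end{remark}

\subsection{The sharp range for stable operators and failure of \texorpdfstring{$H_p^\sigma$}{Sobolev} regularity}

For a unit vector $\theta$ and $\delta\in(0,1/2]$, consider the tube
\[
T_\delta(x,\theta):=\{x+t\theta+w:\ |t|\leq1/2,\ w\perp\theta,\ |w|<\delta\}.
\]
The Nikodym maximal function is $g_\delta^{**}(x):=\sup_\theta\fint_{T_\delta(x,\theta)}|g|$. Let $\mathfrak N_p(\delta)$ be the norm of $g\mapsto g_\delta^{**}$ on $L_p$, and define
\begin{equation}\label{pstar}
p_*(d,\sigma):=\inf\Big\{p>1:\ \sup_\delta\delta^\beta\,\mathfrak N_p(\delta)<\infty\text{ for some }\beta<\sigma\Big\}.
\end{equation}
The Nikodym maximal conjecture in $\bR^d$, $d\geq2$, asserts that
\begin{equation}\label{conj}
\mathfrak N_d(\delta)\leq N_\varepsilon\delta^{-\varepsilon}\quad\text{for every }\varepsilon>0.
\end{equation}
By a theorem of Tao \cite{T99}, it is equivalent to the Kakeya maximal conjecture in $\bR^d$.

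\begin{theorem}\label{thm_stable}
Let $p>p_*(d,\sigma)$. Then the $L_p$ theory holds for every operator \eqref{stable} with VMO coefficients such that $m_x$ has uniformly bounded mass and
\[
\int|a\cdot\xi|^\sigma\,m_x(da)\geq\kappa|\xi|^\sigma\quad\text{for all }x,\xi\in\bR^d.
\]
\end{theorem}

The counterexamples are perturbations of the fractional Laplacian by a single vector field:
\[
L^bu(x):=-\partial^\sigma u(x)-\partial^\sigma_{b(x)}u(x),\qquad|b|\leq1.
\]
This is \eqref{stable} with $m_x$ equal to $\delta_{b(x)}$ plus a multiple of the surface measure on the unit sphere. It is elliptic, and its coefficients are VMO if $b$ is uniformly continuous.

\begin{theorem}\label{thm_counter}
Let $p\in(1,\infty)$, and suppose that $p<p_*(d,\sigma)$ or $p\leq d/(1+\sigma)$. There is a smooth vector field $b$, with $|b|\leq1$ and $b(x)\to0$ as $|x|\to\infty$, such that
\[
\sup_{u\in C_c^\infty\setminus\{0\}}\frac{\|L^bu\|_p}{\|u\|_{H_p^\sigma}}=\infty
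\qquad\text{and}\qquad
\inf_{u\in C_c^\infty\setminus\{0\}}\frac{\|L^bu-\lambda u\|_p}{\|u\|_p}=0\quad\text{for every }\lambda\geq0.
\]
If $p\leq d/(1+\sigma)$, one can arrange that all derivatives of $b$ are bounded.
\end{theorem}

\begin{corollary}\label{cor_kak}
$(i)$ We have
\[
\max\Big\{1,\frac d{1+\sigma}\Big\}\leq p_*(d,\sigma)\leq\max\Big\{1,\frac d{1+\sigma},\frac{d-2}{2\sigma}\Big\}.
\]
If $\sigma\geq(d-2)/(d+2)$ and $p\in(1,\infty)$, then the $L_p$ theory holds for all the operators of Theorem \ref{thm_stable} if and only if $p>d/(1+\sigma)$.

$(ii)$ For $d\geq2$, the following are equivalent.
\begin{enumerate}
\item[(a)] The conjecture \eqref{conj} is true in $\bR^d$.
\item[(b)] For every $\sigma\in(0,2)$ and $p>\max\{1,d/(1+\sigma)\}$, the $L_p$ theory holds for all the operators of Theorem \ref{thm_stable}.
\item[(c)] For every $\sigma\in(0,2)$ and every uniformly continuous $b$ with $|b|\leq1$, there are $\lambda>0$ and $N$ such that $\|u\|_d\leq N\|L^bu-\lambda u\|_d$ for all $u\in C_c^\infty$.
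\end{enumerate}
\end{corollary}

\begin{remark}
The identification of the threshold with $p_*$ is unconditional for all $d$ and $\sigma$. For $\sigma<(d-2)/(d+2)$ we do not compute $p_*$; by $(ii)$, showing that it always equals the lower bound in $(i)$ amounts to proving \eqref{conj}. Every improvement of Wolff's estimate enlarges the range of $\sigma$ in $(i)$, through \eqref{upper} below. The endpoint $p=p_*$ is left open in the event that $p_*>d/(1+\sigma)$.
\end{remark}

\section{Auxiliary results}\label{sec_aux}

We use four classical facts without proof (see, e.g., \cite{S93}): the Calder\'on--Zygmund theorem under H\"ormander's condition, the Littlewood--Paley inequality, the John--Nirenberg inequality, and the Fefferman--Stein inequality on a cube.

\begin{lemma}\label{lem_log}
Let $p\in(1,\infty)$ and $F_1,\dots,F_J\in L_p$. Then
\[
\big\|\max_i|F_i|\big\|_p\leq N(d,p)\log(2J)\,\big\|\max_iF_i^\#\big\|_p.
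\]
\end{lemma}

\begin{proof}
Let $G:=\max_iF_i^\#$ and $F^*(x):=\max_i\sup_{Q\ni x}|(F_i)_Q|$, with $Q$ dyadic. Then $\max_i|F_i|\leq F^*$ a.e., and $F^*\in L_p$. Fix $t>0$ and $0<s\leq2^{-d-1}$. Let $Q$ be a maximal dyadic cube with $\max_i|(F_i)_Q|>t$, and suppose that it meets $\{G\leq st\}$. Comparison with the parent of $Q$ gives $|(F_i)_Q|\leq t+2^dst\leq3t/2$ for all $i$.

Consider the maximal dyadic cubes $Q'\subset Q$ on which the mean oscillation of $F_i$ exceeds $st$. They lie in $\{G>st\}$. Replace $F_i$ by $(F_i)_{Q'}$ on each of them. The resulting function $\tilde F_i$ has dyadic BMO norm at most $st$ on $Q$.

If $x\in Q$, $F^*(x)>2t$, and $G(x)\leq st$, then for some $i$ an average of $\tilde F_i$ over a dyadic subcube of $Q$ containing $x$ differs from $(\tilde F_i)_Q$ by more than $t/2$. By the John--Nirenberg inequality, such $x$ fill a set of measure at most $N_1Je^{-c/s}|Q|$, with $N_1$ and $c>0$ depending only on $d$. Summing over $Q$, we get
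\[
|\{F^*>2t\}|\leq N_1Je^{-c/s}|\{F^*>t\}|+|\{G>st\}|.
\]
Choose $s$ with $1/s\leq N\log(2J)$ and $N_1Je^{-c/s}\leq2^{-p-1}$. Multiply by $t^{p-1}$, integrate in $t$, and absorb the first term on the right.
\end{proof}

The next lemma shows that taking the supremum over all scales costs only a logarithm. For $k\geq0$ and $j\in\bZ$, let $\cK^k_j:=\cK_{2^{-k},2^{j+k}}$. This operator averages over balls of radius $2^j$ after jumps of size $2^{j+k}$. Put $\cK^kg:=\sup_j\cK^k_jg$.

\begin{lemma}\label{lem_scales}
Under Assumptions \ref{as_fam} and \ref{as_max} $(p)$,
\[
\|\cK^kg\|_p\leq N(d,p,\Lambda)(1+k)^22^{k\beta}\|g\|_p.
\]
\end{lemma}

\begin{proof}
Let $A:=\Lambda2^{k\beta}$, and let $B$ be the norm of $\cK^k$ on $L_p$. It is finite because $\cK^kg\leq N2^{kd}\bM g$. We may assume that $g\geq0$.

Fix $0\leq\phi\in C_c^\infty$ with $\phi\geq1$ on $B_2$. Put $\phi_j:=2^{-jd}\phi(2^{-j}\cdot)$, $g_i:=(\phi_i-\phi_{i+1})*g$, and $G:=(\sum_ig_i^2)^{1/2}$. Then $\|G\|_p\leq N\|g\|_p$ by the Littlewood--Paley inequality.

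At every point of a ball of radius $2^j$, the function $N\phi_j*g$ dominates the average of $g$ over that ball. Hence $\cK^k_jg\leq N\cK^k_j(\phi_j*g)$. Moreover, $\phi_j*g=\phi_{j+k}*g+\sum_{l=0}^{k-1}g_{j+l}$ and $\cK^k_j(\phi_{j+k}*g)\leq N\bM g$. Therefore
\begin{equation}\label{boot}
\cK^kg\leq N\bM g+N\sum_{l=0}^{k-1}\sup_j\cK^k_jg_{j+l}.
\end{equation}
If $p\geq2$, each supremum has $L_p$ norm at most $A(\sum_i\|g_i\|_p^p)^{1/p}\leq A\|G\|_p$, and the lemma follows.

If $p<2$, write $|g_i|=h_i^{p/2}G^{1-p/2}$ with $h_i:=|g_i|^{2/p}G^{1-2/p}$, so that $\sum_ih_i^p=G^p$. H\"older's inequality gives
\[
\sup_j\cK^k_jg_{j+l}\leq\big(\sup_j\cK^k_jh_{j+l}\big)^{p/2}(\cK^kG)^{1-p/2},
\]
and the right-hand side has $L_p$ norm at most $A^{p/2}B^{1-p/2}\|G\|_p$. Now \eqref{boot} yields $B\leq N+NkA^{p/2}B^{1-p/2}$, whence $B\leq N+Nk^{2/p}A$.
\end{proof}

\section{Analysis of nonlocal operators}\label{sec_analysis}

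In this section, Assumptions \ref{as_fam} and \ref{as_max} $(p)$ are in force and $\kappa\in(0,1]$ is fixed. The constants $N$ depend only on $d,n,\sigma,p,\eta,\beta,\Lambda,\kappa$, and on the exponent $q$ when it appears. Let $\cC$ be the set of all mixtures $\int\nu_a\,m(da)$ with $m\geq0$ of mass at most $\Lambda$. For $r\in2^\bZ$, put
\[
\varepsilon:=\frac{\sigma-\beta}2\in(0,1),\qquad\omega_r(x):=\Big(1+\frac{|x|}r\Big)^{\varepsilon},\qquad\Gamma_r(x):=r^{-d}\Big(1+\frac{|x|}r\Big)^{-d-1}.
\]
Note that $\omega_r(x+y)\leq\omega_r(x)\omega_r(y)$, and that $\Gamma_r\leq N_0\,\Gamma_r*\Gamma_r$ with $N_0=N_0(d)$.

Let $R=2^{k_0}\geq1$ be a number to be fixed in the next lemma. For $\mu\in\cC$, let $\tilde\mu_r$ be the image under $y\mapsto-y$ of the measure $r^\sigma\omega_r(y)1_{|y|\geq Rr}\,\mu(dy)$. Our majorant for all kernels at scale $r$ is
\[
\Theta_{\mu,r}:=\Gamma_r*\sum_{l\geq0}\Big(\frac{16}\kappa\Big)^l\tilde\mu_r^{*l},
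\]
where $\tilde\mu_r^{*0}$ is the Dirac mass at the origin.

\begin{lemma}\label{lem_S}
One can choose $R\leq N$ so that every $\tilde\mu_r$ has mass at most $\kappa/32$, and so that there is an order-preserving sublinear operator $\cS$, with norm at most $N$ on $L_p$, satisfying
\[
\bM g+\Theta_{\mu,r}*|g|\leq\cS g\qquad\text{for all }\mu\in\cC,\ r\in2^\bZ.
\]
In particular, $\|\Theta_{\mu,r}\|_1\leq N$.
\end{lemma}

\begin{proof}
By \eqref{fam}, the mass of $\tilde\mu_r$ is at most $NR^{\varepsilon-\sigma}$. Since $\Gamma_r*|g|$ varies by a bounded factor on balls of radius $r$, we have $\Gamma_r*|g|(z)\leq N\fint_{B_r(z)}\bM g$. Splitting the jumps into the annuli $2^kr\leq|y|<2^{k+1}r$, we obtain
\[
\tilde\mu_r*\Gamma_r*|g|\leq N\sum_{k\geq k_0}2^{-k(\sigma-\varepsilon)}\cK^k(\bM g)=:\cR g,
\]
with $N$ independent of $k_0$. By Lemma \ref{lem_scales}, the norm of $\cR$ on $L_p$ is at most $N\sum_{k\geq k_0}(1+k)^22^{-k\varepsilon}$. Take $k_0$ so large that this norm is at most $\kappa/(32N_0)$ and the mass of $\tilde\mu_r$ is at most $\kappa/32$. Then
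\[
\Gamma_r*\tilde\mu_r^{*l}*|g|\leq N_0^l\,\Gamma_r*(\tilde\mu_r*\Gamma_r)^{*l}*|g|\leq NN_0^l\,\bM(\cR^lg).
\]
Thus $\cS g:=N\sum_{l\geq0}(16N_0/\kappa)^l\,\bM(\cR^lg)$ has the required properties.
\end{proof}

Fix an even $\chi\in C_c^\infty$, supported in $\{1/2\leq|\xi|\leq2\}$, with $\sum_{r\in2^\bZ}\chi(r\xi)=1$ for $\xi\neq0$. We call a Fourier multiplier $\mathfrak m$ \emph{admissible with constant $H$} if $|\mathfrak m|\leq H$ and there are $\mu,\mu'\in\cC$ such that the kernels $k_r:=\cF^{-1}[\mathfrak m\,\chi(r\cdot)]$ satisfy
\begin{equation}\label{adm}
|k_r|+r|\nabla k_r|\leq H\omega_r^{-1/2}(\Theta_{\mu,r}+\Theta_{\mu',r}),\qquad r\in2^\bZ.
\end{equation}

\begin{lemma}\label{lem_ker}
Let $2\alpha:=\eta\varepsilon/(2(d+1+\varepsilon))$.

$(i)$ The multiplier $\psi_a(\xi)|\xi|^{-\sigma}$ is admissible with constant $N$.

$(ii)$ The multiplier $(\psi_a-\psi_b)(\xi)|\xi|^{-\sigma}$ is admissible with constant $N|a-b|^{2\alpha}$.

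$(iii)$ If $\mu\in\cC$, $\re\psi_\mu(\xi)\geq\kappa|\xi|^\sigma$, and $\lambda>0$, then $(\lambda+|\xi|^\sigma)/(\lambda+\psi_\mu(\xi))$ is admissible with constant $N$.

$(iv)$ If $\mu\in\cC$, $\zeta\in C_c^\infty(B_1)$, and $\zeta_r:=r^{-d}\zeta(\cdot/r)$, then $|L_\mu\zeta_r|\leq N\|\zeta\|_{C^2}\,r^{-\sigma}\Theta_{\mu,r}$.
\end{lemma}

\begin{proof}
The measure $E\mapsto r^\sigma\mu(rE)$ has symbol $r^\sigma\psi_\mu(\xi/r)$; for $\sigma=1$ this uses the cancellation. It inherits the tail bound, the cancellation, the ellipticity, and the mass bound of Lemma \ref{lem_S}. Only these properties of $\mu$ are used below, so it suffices to treat $r=1$.

Let $\mu''$ be the image of $1_{|y|\geq R}\,\mu$ under $y\mapsto-y$, so that $\omega_1\mu''=\tilde\mu_1$. Then
\begin{equation}\label{split}
\psi_\mu=\psi^0-\widehat{\mu''},
\end{equation}
where
\[
\psi^0(\xi):=\int_{|y|<R}\big(1-e^{i\xi\cdot y}+i\xi\cdot y^{(\sigma)}\big)\,\mu(dy)+\int_{|y|\geq R}\big(1+i\xi\cdot y^{(\sigma)}\big)\,\mu(dy).
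\]
By the tail bound, $\psi^0$ and its derivatives up to order $d+2$ are bounded by $N$ on $\{|\xi|\leq2\}$. After scaling, this also gives $|\psi_\mu(\xi)|\leq N|\xi|^\sigma$.

If $h$ is smooth and supported in $\supp\chi$, then $\cF^{-1}h$ and its gradient are bounded by $N\|h\|_{C^{d+2}}(1+|x|)^{-d-2}$. Since $\omega_1$ is submultiplicative and $\varepsilon<1$, the function $k:=\cF^{-1}[h\,(\widehat{\mu''})^l]$ satisfies
\begin{equation}\label{basic}
\omega_1\,(|k|+|\nabla k|)\leq N\|h\|_{C^{d+2}}\,\Gamma_1*\tilde\mu_1^{*l},
\end{equation}
with $N$ independent of $l$.

$(i)$ By \eqref{split} and \eqref{basic} with $l=0,1$, we have $|k_1|+|\nabla k_1|\leq N\omega_1^{-1}\Theta_{\nu_a,1}$.

$(ii)$ Let $\Theta:=\Theta_{\nu_a,r}+\Theta_{\nu_b,r}$. The proof of $(i)$ gives $|k_r|+r|\nabla k_r|\leq N\omega_r^{-1}\Theta$. On the other hand, \eqref{fam} and $\Theta\geq\Gamma_r$ give
\[
|k_r|+r|\nabla k_r|\leq N|a-b|^\eta r^{-d}\leq N|a-b|^\eta(1+|x|/r)^{d+1}\Theta.
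\]
Take the geometric mean of these two bounds, with weight $\varepsilon/(2(d+1+\varepsilon))$ on the second.

$(iii)$ The multiplier is bounded by $1/\kappa$. Let $D:=\lambda+\psi^0$. On $\supp\chi$ we have $|\widehat{\mu''}|\leq\kappa/32$, and hence $\re D\geq\lambda+\kappa/8$. Therefore
\[
\chi\,\frac{\lambda+|\xi|^\sigma}{\lambda+\psi_\mu}=\sum_{l\geq0}h_l\,(\widehat{\mu''})^l,\qquad h_l:=\chi\,\frac{\lambda+|\xi|^\sigma}{D^{l+1}}.
\]
Uniformly in $\lambda$,
\[
\|h_l\|_{C^{d+2}}\leq N(l+1)^{d+2}(8/\kappa)^l\leq N(16/\kappa)^l.
\]
Summing \eqref{basic} over $l$ gives $|k_1|+|\nabla k_1|\leq N\omega_1^{-1}\Theta_{\mu,1}$.

$(iv)$ The function $L_\mu\zeta-\mu''*\zeta$ is supported in $B_{R+1}$ and bounded by $N\|\zeta\|_{C^2}$. Also, $|\mu''*\zeta|\leq N\|\zeta\|_{C^2}\,\Gamma_1*\tilde\mu_1$.
\end{proof}

\begin{lemma}\label{lem_osc}
Let $T$ be the operator whose multiplier is admissible with constant $H$, and let $q\in(1,\infty)$. Then $T$ has norm at most $NH$ on $L_q$. If $g\in L_p$, $q<p$, $K\geq2$, and $B=B_\rho(x_0)$, then
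\begin{equation}\label{osc}
\fint_B|Tg-(Tg)_B|\leq NHK^{d/q}\Big(\fint_{KB}|g|^q\Big)^{1/q}+NHK^{-\varepsilon/2}\,\bM(\cS g)(x_0).
\end{equation}
\end{lemma}

\begin{proof}
Assume that $H=1$. By \eqref{adm} and $\|\Theta_{\mu,r}\|_1\leq N$,
\[
\sum_r\int_{|x|>2|y|}|k_r(x-y)-k_r(x)|\,dx\leq N\sum_r\min\Big\{\frac{|y|}r,\Big(\frac r{|y|}\Big)^{\varepsilon/2}\Big\}\leq N.
\]
The partial sums of $\sum_rk_r$ thus satisfy H\"ormander's condition uniformly. Their multipliers are uniformly bounded, so the Calder\'on--Zygmund theorem gives the first assertion.

The $L_q$ bound shows that $T(g1_{KB})$ contributes at most the first term in \eqref{osc}. Let $g':=g1_{(KB)^c}$, so that $Tg'=\sum_rk_r*g'$ in $L_p$. Points of $B$ are at distance at least $K\rho/2$ from $(KB)^c$. Hence \eqref{adm} and Lemma \ref{lem_S} give
\[
|k_r*g'|+r|\nabla k_r*g'|\leq N\Big(\frac r{K\rho}\Big)^{\varepsilon/2}\cS g\quad\text{on }B.
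\]
We use the bound on $k_r*g'$ when $r\leq\rho$, and the gradient bound with the Poincar\'e inequality when $r>\rho$. It follows that the mean oscillation of $Tg'$ on $B$ is at most
\[
NK^{-\varepsilon/2}\Big(\sum_{r\leq\rho}(r/\rho)^{\varepsilon/2}+\sum_{r>\rho}(\rho/r)^{1-\varepsilon/2}\Big)\fint_B\cS g\leq NK^{-\varepsilon/2}\,\bM(\cS g)(x_0).\qedhere
\]
\end{proof}

\section{Proof of the main results}\label{sec_proof}

Throughout this section, fix $1<q<q_1<p$, depending only on $p$.

\subsection{Proof of the boundedness of operators}

\begin{proof}[Proof of Theorem \ref{thm_bound}]
We use Section \ref{sec_analysis} with $\kappa=1$. After a dilation of $\bR^n$, the diameter of $\cA$ is at most $1$. Put $v:=\partial^\sigma u$. Lemma \ref{lem_ker} and Lemma \ref{lem_osc} with $K=2$ give $\|L_au\|_p\leq N\|v\|_p$ and
\begin{equation}\label{sharp}
(L_au-L_bu)^\#\leq N|a-b|^{2\alpha}G,\qquad G:=\bM_qv+\bM(\cS v).
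\end{equation}
The function $G$ does not depend on $a$ or $b$, and $\|G\|_p\leq N\|v\|_p$.

For $k\geq0$, let $\cA_k$ be a maximal $2^{-k}$-separated subset of $\cA$. It has at most $N2^{kn}$ elements. Define
\[
D_k:=\max\big\{|L_au-L_bu|:\ a,b\in\cA_k\cup\cA_{k+1},\ |a-b|\leq2^{2-k}\big\}.
\]
By \eqref{sharp} and Lemma \ref{lem_log}, $\|D_k\|_p\leq N(k+1)2^{-2k\alpha}\|v\|_p$.

Suppose that $2^{-l-1}<|a-b|\leq2^{-l}$. Choose $a_k,b_k\in\cA_k$ within $2^{-k}$ of $a$ and $b$, respectively. Telescope along $(a_k)_{k\geq l}$ and $(b_k)_{k\geq l}$, using the continuity of $a\mapsto L_au(x)$. This gives
\[
|L_au-L_bu|\leq D_l+2\sum_{k\geq l}D_k\leq N|a-b|^\alpha\sum_{k\geq0}2^{k\alpha}D_k.
\]
Hence $U\leq|L_{a_0}u|+N\sum_k2^{k\alpha}D_k$ for any fixed $a_0\in\cA$, and $\|U\|_p\leq N\|v\|_p$. Finally, $|Lu|\leq\Lambda U$.
\end{proof}

\subsection{Proof of the a priori estimate and solvability}

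\begin{proof}[Proof of Theorem \ref{thm_solv}]
By Theorem \ref{thm_bound}, it suffices to prove \eqref{est} for $u\in C_c^\infty$. Let
\[
f:=\lambda u-Lu,\qquad v:=(\lambda+\partial^\sigma)u,
\]
and let $U$ be given by \eqref{U}. Since $\lambda(\lambda+\partial^\sigma)^{-1}$ is convolution with a probability measure,
\begin{equation}\label{uv}
\lambda\|u\|_p+\|\partial^\sigma u\|_p\leq3\|v\|_p.
\end{equation}

\textbf{Step 1.} We claim that
\begin{equation}\label{diff}
|L_{\mu_x}u(x)-L_{\mu_z}u(x)|\leq N\|m_x-m_z\|_*^\alpha\,U(x).
\end{equation}
Let $|F|\leq1$ and $|F(a)-F(b)|\leq|a-b|^\alpha$ on $\cA$, and let $t\in(0,1]$. The function $F_t(a):=\min_b(F(b)+t^{\alpha-1}|a-b|)$ is $t^{\alpha-1}$-Lipschitz, with $|F_t|\leq1$ and $|F-F_t|\leq t^\alpha$. Thus
\[
\Big|\int F\,d(m_x-m_z)\Big|\leq2\Lambda t^\alpha+t^{\alpha-1}\|m_x-m_z\|_*.
\]
Taking $t=\|m_x-m_z\|_*/(2\Lambda)$ and $F(a)=L_au(x)/U(x)$ proves \eqref{diff}.

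\textbf{Step 2.} Let $K\geq2$, and let $B=B_\rho(x_0)$ with $\rho\leq R_0/K$. By Assumption \ref{as_vmo}, there is $z\in KB$ with $\fint_{KB}\|m_x-m_z\|_*\,dx\leq\gamma$. Put
\[
\mu:=\mu_z,\qquad g:=(\lambda-L_\mu)u=f+(L-L_\mu)u.
\]
Then $v=Tg$, where $T$ has the multiplier of Lemma \ref{lem_ker} $(iii)$. By \eqref{diff}, we have $|g|\leq|f|+NU$ everywhere. By \eqref{diff}, H\"older's inequality, and $\|m_x-m_z\|_*\leq2\Lambda$,
\begin{equation}\label{gloc}
\Big(\fint_{KB}|g|^q\Big)^{1/q}\leq\bM_qf(x_0)+N\gamma^{\alpha_1}\bM_{q_1}U(x_0),
\end{equation}
where $\alpha_1:=\min\{\alpha,1/q-1/q_1\}$. Lemma \ref{lem_osc} now yields
\begin{equation}\label{vosc}
\fint_B|v-(v)_B|\leq N\Phi(x_0),
\end{equation}
where
\[
\Phi:=K^{d/q}\big(\bM_qf+\gamma^{\alpha_1}\bM_{q_1}U\big)+K^{-\varepsilon/2}\,\bM\big(\cS(|f|+U)\big).
\]

\textbf{Step 3.} Let $r$ be the largest element of $2^\bZ$ with $\sqrt d\,r\leq R_0/K$, and let $Q$ be a dyadic cube of side $r$. By \eqref{vosc}, the sharp function of $v$ over the dyadic subcubes of $Q$ is at most $N\Phi$. The Fefferman--Stein inequality on $Q$ gives
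\begin{equation}\label{FS}
\|v-(v)_Q\|_{L_p(Q)}\leq N\|\Phi\|_{L_p(Q)}.
\end{equation}
To bound $(v)_Q$, fix $\zeta\in C_c^\infty(B_1)$ with integral one. Let $x_0\in Q$, and let $\mu$ and $g$ be as in Step 2 for $B=B_{\sqrt d\,r}(x_0)$. By \eqref{vosc}, we have $|(v)_Q-\zeta_r*v(x_0)|\leq N\Phi(x_0)$. Since $v=g+L_\mu u+\partial^\sigma u$,
\[
\zeta_r*v=\zeta_r*g+(L_\mu\zeta_r+\partial^\sigma\zeta_r)*u.
\]
At $x_0$, the first term is at most $N\Phi(x_0)$ by \eqref{gloc}. The second is at most $Nr^{-\sigma}\cS u(x_0)$, by Lemma \ref{lem_ker} $(iv)$ and the bound $|\partial^\sigma\zeta(x)|\leq N(1+|x|)^{-d-\sigma}$. Hence $|(v)_Q|\leq N\Phi+Nr^{-\sigma}\cS u$ on $Q$.

Combine this with \eqref{FS}, sum over $Q$, and use $\|U\|_p\leq N\|\partial^\sigma u\|_p$. We obtain
\[
\|v\|_p\leq NK^{d/q}\|f\|_p+N\big(K^{d/q}\gamma^{\alpha_1}+K^{-\varepsilon/2}\big)\|\partial^\sigma u\|_p+NK^\sigma R_0^{-\sigma}\|u\|_p.
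\]
Choose first $K$ large, then $\gamma$ small, and finally $\lambda R_0^\sigma$ large. By \eqref{uv}, the last two terms can then be absorbed, and \eqref{est} follows.

\textbf{Step 4.} The coefficients $(1-t)m_0+tm_x$, $t\in[0,1]$, satisfy the same assumptions as $m_x$. For $t=0$, the operator is $L_{\mu_0}$. In that case $u=-(\lambda+\partial^\sigma)^{-1}Tf\in H_p^\sigma$ solves \eqref{eq}, where $T$ has the multiplier of Lemma \ref{lem_ker} $(iii)$ with $\mu=\mu_0$ and is bounded on $L_p$. The method of continuity gives existence for $t=1$, and uniqueness follows from \eqref{est}.
\end{proof}

\subsection{Verification of the assumptions}

\begin{proof}[Proof of Corollary \ref{cor_sde}]
For any family satisfying the tail bound, H\"older's inequality gives
\[
\cK_{\delta,r}g(x)\leq N\delta^{-d/p}\Big(\fint_{B_{3r}(x)}|g|^p\Big)^{1/p}.
\]
So Assumption \ref{as_max} $(p)$ holds with $\beta=d/p$ when $p>d/\sigma$. If $\nu_a(dy)\leq N|y|^{-d-\sigma}dy$, then $\cK_{\delta,r}g(x)\leq N\fint_{B_{3r}(x)}|g|$, and it holds with $\beta=0$ for every $p$. In both parts of the corollary $m_x$ is a Dirac mass, and $\|\delta_a-\delta_b\|_*\leq|a-b|$, so the coefficients are VMO. It remains to check the second condition in \eqref{fam} and, in $(i)$, the ellipticity.

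In $(i)$, let $\cA$ be the closure of the range of $A(\cdot)$. We have $\psi_A(\xi)=\psi_\nu(A^T\xi)$, which gives Assumption \ref{as_ell}. Moreover,
\[
|\psi_\nu(\xi)-\psi_\nu(\xi')|\leq N|\xi-\xi'|^{\sigma/2}(|\xi|+|\xi'|)^{\sigma/2}.
\]
Indeed, by scaling we may assume that $|\xi|+|\xi'|=1$. In \eqref{split} with $R=1$, the function $\psi^0$ is Lipschitz on the unit ball, and $\widehat{\mu''}$ is $\sigma/2$-H\"older because $\int|y|^{\sigma/2}\mu''(dy)\leq N$. Thus \eqref{fam} holds with $\eta=\sigma/2$.

In $(ii)$, apply \eqref{split} to the signed measure $\nu_a-\nu_b$. This gives
\[
|\psi_a(\xi)-\psi_b(\xi)|\leq N\sup_y|k(a,y)-k(b,y)|\,|\xi|^\sigma.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_stable}]
Let $\cA$ be the closed unit ball of $\bR^d$ and $L_a=-\partial_a^\sigma$. Then $\psi_a(\xi)=|a\cdot\xi|^\sigma$, and \eqref{fam} holds with $\eta=\min\{1,\sigma\}$. For $a=|a|\theta$, the measure $\nu_a$ is the image of $c_\sigma|a|^\sigma|t|^{-1-\sigma}dt$ under $t\mapsto t\theta$. Hence
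\[
\cK_{\delta,r}g(x)\leq N\sup_\theta\frac1r\int_{-2r}^{2r}\fint_{B_{\delta r}(x+t\theta)}|g|\,dt.
\]
The right-hand side is at most $N$ times the supremum of the averages of $|g|$ over tubes centered at $x$ of length $6r$ and radius $\delta r$. So $\cK_{\delta,r}$ has norm at most $N\mathfrak N_p(\delta/6)$ on $L_p$.

Since $p>p_*$, there are $p'<p$ and $\beta\in[0,\sigma)$ with $\mathfrak N_{p'}(\delta)\leq N\delta^{-\beta}$. Interpolation with $\mathfrak N_\infty(\delta)=1$ gives the same bound for $p$. Thus Assumption \ref{as_max} $(p)$ holds, and Theorems \ref{thm_bound} and \ref{thm_solv} apply.
\end{proof}

\section{Counterexamples and the Kakeya conjecture}\label{sec_counter}

The counterexamples use functions $W$, small in $H_p^\sigma$, for which $-\partial^\sigma_{b(x)}W$ reproduces a fixed bump. We write $\partial_b^\sigma W$ for the function $x\mapsto\partial^\sigma_{b(x)}W(x)$, and use repeatedly that $\partial^\sigma_{sa}=s^\sigma\partial_a^\sigma$ for $s\geq0$.

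\subsection{Test functions}

\begin{lemma}\label{lem_focus}
Let $1<p\leq d/(1+\sigma)$. There are a nonzero $\varphi\in C_c^\infty$, a vector field $b\in C_c^\infty(B_4)$ with $|b|\leq1$, and functions $W_k\in C_c^\infty$ such that
\[
\|W_k\|_{H_p^\sigma}+\|\varphi+\partial_b^\sigma W_k\|_p\to0\quad\text{as }k\to\infty.
\]
\end{lemma}

\begin{proof}
Note that $d\geq2$ and $p<d$. Take a radial $0\leq w\in C_c^\infty(B_1)$ with $\int_\bR w(te_1)\,dt=1$, and set
\[
W_k(x):=\frac1k\sum_{j=k+1}^{2k}2^jw(2^jx).
\]
Then $0\leq W_k\leq Nk^{-1}|x|^{-1}1_{B_1}$, so $\|W_k\|_p\to0$. Since $|\partial^\sigma w(x)|\leq N(1+|x|)^{-d-\sigma}$,
\[
k|\partial^\sigma W_k(x)|\leq N\min\big\{2^{2k(1+\sigma)},\ |x|^{-1-\sigma},\ 2^{k(1-d)}|x|^{-d-\sigma}\big\}.
\]
Use these three bounds on $\{|x|\leq2^{-2k}\}$, $\{2^{-2k}<|x|\leq2^{-k}\}$, and $\{|x|>2^{-k}\}$, respectively. As $p(1+\sigma)\leq d$, we obtain $\|\partial^\sigma W_k\|_p\leq Nk^{1/p-1}\to0$.

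Let $\zeta(x):=\exp(-1/(1-|x-2e_1|^2))$ in $B_1(2e_1)$, and $\zeta:=0$ elsewhere. Both $\zeta$ and $\zeta^\sigma$ are smooth. Define
\[
b(x):=\zeta(x)\frac x{|x|},\qquad\varphi(x):=c_\sigma\zeta(x)^\sigma|x|^{-1-\sigma}.
\]
For $x\in\supp\zeta$ we have $W_k(x)=0$, and the line through $x$ in the direction $x/|x|$ passes through the origin. Hence, by \eqref{dir},
\[
-\partial_b^\sigma W_k(x)=c_\sigma\zeta(x)^\sigma\int_\bR W_k(te_1)\,\big||x|-t\big|^{-1-\sigma}dt\longrightarrow\varphi(x)
\]
uniformly on $\supp\zeta$. Both sides vanish elsewhere.
\end{proof}

\begin{lemma}\label{lem_nik}
Let $1<p<p_*(d,\sigma)$, and let $Q_0:=[-1/2,1/2]^d$. There is a nonzero $\varphi\in C_c^\infty$ with the following property. For every $\tau_0>0$, there are a vector field $b\in C_c^\infty(2Q_0)$ with $|b|\leq1$ and a function $W\in C_c^\infty$ such that
\[
\|W\|_{H_p^\sigma}+\|\varphi+\partial_b^\sigma W\|_p\leq\tau_0.
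\]
\end{lemma}

\begin{proof}
Let $\tau\in(0,1)$. The constants below depend only on $d,\sigma,p$.

\textbf{Step 1.} The operators $g\mapsto\delta^\sigma g_\delta^{**}$ are not of weak type $(p,p)$ uniformly in $\delta$. Otherwise, Marcinkiewicz interpolation with $L_\infty$ would give $\mathfrak N_{p'}(\delta)\leq N(p')\delta^{-\sigma p/p'}$ for all $p'>p$, and then $p_*\leq p$. So there are $\delta$ and $0\leq g\in L_p$ with
\[
|\{g_\delta^{**}>1\}|>\tau^{-2}\delta^{-\sigma p}\|g\|_p^p.
\]
On a unit cube $Q$, the function $g_\delta^{**}$ depends only on $g1_{3Q}$. Sum over a tiling by unit cubes, select one of them, and translate it to $Q_0$. We may then assume that $g$ is supported in $3Q_0$ and that $E:=Q_0\cap\{g_\delta^{**}>1\}$ satisfies
\[
|E|>3^{-d}\tau^{-2}\delta^{-\sigma p}\|g\|_p^p.
\]

\textbf{Step 2.} Let $J:=\lceil1/(\tau|E|)\rceil\leq2/(\tau|E|)$, and let $z_1,\dots,z_J$ be independent and uniformly distributed in $2Q_0$. A given point of $Q_0$ lies in $z_i+E$ with probability $2^{-d}|E|$. Hence, for some choice of the $z_i$, the sets $z_i+E$ cover all of $Q_0$ except a set of measure at most $\exp(-2^{-d}/\tau)$. The compactly supported function $F:=\max_ig(\cdot-z_i)$ then satisfies
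\begin{equation}\label{F}
\|F\|_p^p\leq J\|g\|_p^p\leq N\tau\delta^{\sigma p},\qquad|Q_0\cap\{F_\delta^{**}\leq1\}|\leq\exp(-2^{-d}/\tau).
\end{equation}

\textbf{Step 3.} Fix $0\leq\phi\in C_c^\infty(B_3)$ with $\phi\geq1$ on $B_2$, and put
\[
W:=\delta^{-d}\phi(\cdot/\delta)*F,\qquad\bar F(x):=\fint_{B_{4\delta}(x)}F.
\]
Since $\partial^\sigma\phi\in L_1$, \eqref{F} gives
\begin{equation}\label{W}
\|W\|_{H_p^\sigma}+\delta^{-\sigma}\|\bar F\|_p\leq N\delta^{-\sigma}\|F\|_p\leq N\tau^{1/p}.
\end{equation}
Suppose that $F_\delta^{**}(x)>1$, and choose $\theta$ so that the average of $F$ over $T_\delta(x,\theta)$ exceeds $1$. For $z$ in this tube,
\[
\int_{-1/2}^{1/2}\delta^{-d}\phi\Big(\frac{x+t\theta-z}\delta\Big)\,dt\geq\delta^{1-d}.
\]
Hence $\int_{-1/2}^{1/2}W(x+t\theta)\,dt\geq c_1>0$.

On $B_\delta(x)$ we have $W+\delta^2|D^2W|\leq N\bar F(x)$. In \eqref{dir}, use the bound on $D^2W$ for $t\leq\delta$, and use $W\geq0$ for $t>\delta$. This gives
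\[
-\partial_\theta^\sigma W(x)\geq c_\sigma\int_{\delta<|t|\leq1/2}W(x+t\theta)\,dt-N\delta^{-\sigma}\bar F(x)\geq c_\sigma c_1-N\delta^{-\sigma}\bar F(x).
\]
Let $c_2:=c_\sigma c_1/2$, and let $Q'$ be the set of $x\in Q_0$ at which $-\partial_\theta^\sigma W(x)>c_2$ for some unit vector $\theta$. By \eqref{F}, \eqref{W}, and Chebyshev's inequality,
\[
|Q_0\setminus Q'|\leq\exp(-2^{-d}/\tau)+N\tau.
\]

\textbf{Step 4.} Fix a nonzero $\varphi\in C_c^\infty(Q_0)$ with $0\leq\varphi\leq c_2$. It does not depend on $\tau$. For $x\in Q'$, let $\theta(x)$ be the first term of a fixed dense sequence of unit vectors for which $-\partial_\theta^\sigma W(x)>c_2$. Define
\[
b_0(x):=\Big(\frac{\varphi(x)}{-\partial^\sigma_{\theta(x)}W(x)}\Big)^{1/\sigma}\theta(x)\quad\text{on }Q',\qquad b_0:=0\quad\text{elsewhere}.
\]
Then $b_0$ is measurable, $|b_0|\leq1$, and $\varphi+\partial^\sigma_{b_0}W=\varphi1_{Q_0\setminus Q'}$.

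The function $(x,a)\mapsto\partial_a^\sigma W(x)$ is bounded and continuous on $\bR^d\times\overline B_1$. By dominated convergence, a sufficiently fine mollification $b$ of $b_0$ satisfies $\|\partial_b^\sigma W-\partial_{b_0}^\sigma W\|_p\leq\tau$. The assertion follows by taking $\tau$ small.
\end{proof}

\subsection{Proof of the counterexamples}

\begin{proof}[Proof of Theorem \ref{thm_counter}]
We use Lemma \ref{lem_focus} if $p\leq d/(1+\sigma)$, and Lemma \ref{lem_nik} otherwise. In either case we have a fixed $\varphi$, and pairs $(b,W)$ for which
\[
\tau:=\|W\|_{H_p^\sigma}+\|\varphi+\partial_b^\sigma W\|_p
\]
is as small as we like. The fields $b$ satisfy $|b|\leq1$ and are supported in a fixed ball, so $\|\partial_b^\sigma\varphi\|_p\leq N(\varphi)$. In the first case, $b$ itself is fixed.

\textbf{Step 1.} Given $\lambda'>0$ and $s\in(0,1]$, let $u:=\varphi+\lambda's^{-\sigma}W$. Then
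\[
(\lambda'-L^{sb})u=\partial^\sigma\varphi+s^\sigma\partial_b^\sigma\varphi+\lambda'(\varphi+\partial_b^\sigma W)+\lambda's^{-\sigma}(\lambda'+\partial^\sigma)W.
\]
If $\tau$ is small, depending on $\lambda'$ and $s$, it follows that
\begin{equation}\label{block}
u\neq0,\qquad\|(\lambda'-L^{sb})u\|_p\leq N_1\|u\|_p,
\end{equation}
where $N_1$ depends on $\varphi$ but not on $\lambda'$ or $s$.

\textbf{Step 2.} Let $(\lambda_i)$ be a sequence in which every positive rational number occurs infinitely often. Apply Step 1 with $\lambda'=\lambda_ii^\sigma$ and $s=2^{-i}$, and put
\[
b_i:=2^{-i}b(\cdot/i),\qquad u_i:=u(\cdot/i),\qquad V_i:=W(\cdot/i).
\]
By \eqref{block} and scaling,
\begin{equation}\label{block2}
\|(\lambda_i-L^{b_i})u_i\|_p\leq N_1i^{-\sigma}\|u_i\|_p.
\end{equation}
As $\tau\to0$ we have $\|\partial_b^\sigma W\|_p\to\|\varphi\|_p>0$ and $\|W\|_{H_p^\sigma}\to0$. So we can also require that
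\begin{equation}\label{block3}
\|\partial^\sigma_{b_i}V_i\|_p\geq i\,\|V_i\|_{H_p^\sigma}>0.
\end{equation}

\textbf{Step 3.} For $|a|\leq1$ and $x\notin\supp u_i$, formula \eqref{dir} gives
\[
|\partial_a^\sigma u_i(x)|\leq N\|u_i\|_\infty\operatorname{dist}(x,\supp u_i)^{-\sigma}.
\]
We can therefore translate the triples $(b_i,u_i,V_i)$ one after another, so far apart that the supports of the $b_i$ are disjoint and tend to infinity, and
\[
\|\partial^\sigma_{b_j}u_i\|_p\leq2^{-i-j}\|u_i\|_p\qquad\text{for }i\neq j.
\]
Indeed, only finitely many conditions are involved at each stage.

Let $\mathbf b:=\sum_ib_i$. This field is smooth, bounded by $1$, and tends to zero at infinity. When $p\leq d/(1+\sigma)$, all its derivatives are bounded, since the same $b$ is used for every $i$.

By the disjointness of the supports, $\partial_{\mathbf b}^\sigma=\sum_j\partial^\sigma_{b_j}$ and $|\partial^\sigma_{\mathbf b}V_i|\geq|\partial^\sigma_{b_i}V_i|$. Hence \eqref{block3} gives $\|L^{\mathbf b}V_i\|_p\geq(i-1)\|V_i\|_{H_p^\sigma}$, which is the first assertion. By \eqref{block2},
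\[
\|(\lambda_i-L^{\mathbf b})u_i\|_p\leq(N_1i^{-\sigma}+2^{-i})\|u_i\|_p.
\]
So the infimum in the theorem vanishes at every positive rational $\lambda$. It is a $1$-Lipschitz function of $\lambda$, and therefore vanishes for all $\lambda\geq0$.
\end{proof}

\subsection{The critical exponent}

\begin{proof}[Proof of Corollary \ref{cor_kak}]
If $d=1$, then $g_\delta^{**}$ is a single average and $p_*=1$, so $(i)$ follows from Theorem \ref{thm_stable}. Let $d\geq2$. For $g=1_{B_\delta}$ we have $g_\delta^{**}\geq c\delta$ on $B_{1/4}$. Thus $\mathfrak N_p(\delta)\geq c\delta^{1-d/p}$, which gives the lower bound for $p_*$.

Suppose that, for some $p_0\in(1,d]$,
\begin{equation}\label{p0}
\mathfrak N_{p_0}(\delta)\leq N_\varepsilon\delta^{1-d/p_0-\varepsilon}\quad\text{for every }\varepsilon>0.
\end{equation}
Interpolate with the trivial bounds $\mathfrak N_1(\delta)\leq N\delta^{1-d}$ and $\mathfrak N_\infty(\delta)=1$. We get $\mathfrak N_p(\delta)\leq N\delta^{-\beta}$ for every $\beta>\max\{d/p-1,(d-p_0)/p\}$. Consequently,
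\begin{equation}\label{upper}
p_*(d,\sigma)\leq\max\Big\{1,\frac d{1+\sigma},\frac{d-p_0}\sigma\Big\}.
\end{equation}

$(i)$ The estimate \eqref{p0} holds with $p_0=(d+2)/2$, by \cite{C77} for $d=2$ and by \cite{W95} for $d\geq3$. Wolff states it from $L_{p_0}$ to $L_q$ with $q=(d-1)p_0/(p_0-1)\geq p_0$. That form implies \eqref{p0}, because $g_\delta^{**}$ on a unit cube $Q$ depends only on $g1_{3Q}$. Now \eqref{upper} is the asserted upper bound. Finally, $(d-2)/(2\sigma)\leq d/(1+\sigma)$ exactly when $\sigma\geq(d-2)/(d+2)$. The last claim in $(i)$ then follows from Theorems \ref{thm_stable} and \ref{thm_counter}.

$(ii)$ If (a) holds, then \eqref{upper} with $p_0=d$ and Theorem \ref{thm_stable} give (b). Statement (c) is contained in the case $p=d$ of (b).

Assume (c). The field in Theorem \ref{thm_counter} is uniformly continuous, so that theorem forces $p_*(d,\sigma)\leq d$ for every $\sigma\in(0,2)$. Hence $\mathfrak N_p(\delta)\leq N(p,\sigma)\delta^{-\sigma}$ for all $p>d$ and all $\sigma\in(0,2)$. Interpolate with $\mathfrak N_1(\delta)\leq N\delta^{1-d}$, taking $p$ close to $d$ and $\sigma$ close to $0$. This gives \eqref{conj}.
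\end{proof}

\begin{thebibliography}{99}

\bibitem{BC06} R. F. Bass and Z.-Q. Chen, \emph{Systems of equations driven by stable processes}, Probab. Theory Related Fields 134 (2006), 175--214.

\bibitem{CFL93} F. Chiarenza, M. Frasca, and P. Longo, \emph{$W^{2,p}$-solvability of the Dirichlet problem for nondivergence elliptic equations with VMO coefficients}, Trans. Amer. Math. Soc. 336 (1993), 841--853.

\bibitem{CDR86} M. Christ, J. Duoandikoetxea, and J. L. Rubio de Francia, \emph{Maximal operators related to the Radon transform and the Calder\'on--Zygmund method of rotations}, Duke Math. J. 53 (1986), 189--209.

\bibitem{C77} A. C\'ordoba, \emph{The Kakeya maximal function and the spherical summation multipliers}, Amer. J. Math. 99 (1977), 1--22.

\bibitem{DJK23} H. Dong, P. Jung, and D. Kim, \emph{Boundedness of non-local operators with spatially dependent coefficients and $L_p$-estimates for non-local equations}, Calc. Var. Partial Differential Equations 62 (2023), Paper No. 62.

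\bibitem{DJK26} H. Dong, P. Jung, and D. Kim, \emph{Boundedness and $L_p$-estimates for non-local operators with square-Dini continuous coefficients}, arXiv:2611.31039.

\bibitem{DK12} H. Dong and D. Kim, \emph{On $L_p$-estimates for a class of non-local elliptic equations}, J. Funct. Anal. 262 (2012), 1166--1199.

\bibitem{DR25} H. Dong and J. Ryu, \emph{$L_p$-estimates for nonlocal equations with general L\'evy measures}, arXiv:2512.24704.

\bibitem{FR24} X. Fern\'andez-Real and X. Ros-Oton, \emph{Schauder and Cordes--Nirenberg estimates for nonlocal elliptic equations with singular kernels}, arXiv:2308.11383.

\bibitem{GHS06} L. Grafakos, P. Honz\'ik, and A. Seeger, \emph{On maximal functions for Mikhlin--H\"ormander multipliers}, Adv. Math. 204 (2006), 363--378.

\bibitem{KKS21} V. Knopova, A. Kulik, and R. L. Schilling, \emph{Construction and heat kernel estimates of general stable-like Markov processes}, Dissertationes Math. 569 (2021).

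\bibitem{K07} N. V. Krylov, \emph{Parabolic and elliptic equations with VMO coefficients}, Comm. Partial Differential Equations 32 (2007), 453--475.

\bibitem{KRS21} T. Kulczycki, M. Ryznar, and P. Sztonyk, \emph{Strong Feller property for SDEs driven by multiplicative cylindrical stable noise}, Potential Anal. 55 (2021), 75--126.

\bibitem{L26} C. Liu, preprint (2026), as described in \cite{R26,DJK26}.

\bibitem{MP14} R. Mikulevi\v{c}ius and H. Pragarauskas, \emph{On the Cauchy problem for integro-differential operators in Sobolev classes and the martingale problem}, J. Differential Equations 256 (2014), 1581--1626.

\bibitem{NSW78} A. Nagel, E. M. Stein, and S. Wainger, \emph{Differentiation in lacunary directions}, Proc. Nat. Acad. Sci. U.S.A. 75 (1978), 1060--1062.

\bibitem{R26} J. Ryu, \emph{Sobolev regularity for nondivergence form nonlocal equations with irregular kernels}, arXiv:2611.20875.

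\bibitem{S66} S. Sawyer, \emph{Maximal inequalities of weak type}, Ann. of Math. 84 (1966), 157--174.

\bibitem{S61} E. M. Stein, \emph{On limits of sequences of operators}, Ann. of Math. 74 (1961), 140--170.

\bibitem{S93} E. M. Stein, \emph{Harmonic Analysis: Real-Variable Methods, Orthogonality, and Oscillatory Integrals}, Princeton University Press, 1993.

\bibitem{T99} T. Tao, \emph{The Bochner--Riesz conjecture implies the restriction conjecture}, Duke Math. J. 96 (1999), 363--375.

\bibitem{W95} T. Wolff, \emph{An improved bound for Kakeya type maximal functions}, Rev. Mat. Iberoamericana 11 (1995), 651--674.

\bibitem{Z13} X. Zhang, \emph{$L^p$-maximal regularity of nonlocal parabolic equations and applications}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 30 (2013), 573--614.

\end{thebibliography}

\end{document}
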